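\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{overview}{Overview}
\newtheorem*{Question}{Question}
\newtheorem*{Assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}_2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\HB}{\mathrm{H}^{BM}}
\newcommand{\HH}{\mathrm{H}}
\DeclareMathOperator{\actdim}{actdim}
\DeclareMathOperator{\cadim}{cadim}
\DeclareMathOperator{\cobdim}{cobdim}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\GL}{GL}

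\begin{document}
\title{Action dimension and aspherical manifolds without compact models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the action dimension of a group can be smaller than its cocompact action dimension, even when the group has a finite classifying space. For every $n\geq 6$, we find an open aspherical $n$-manifold which is homotopy equivalent to a finite complex but not to any compact $n$-manifold. The proof uses a nonabelian coarse obstruction to proper actions, which lets us encode the halting problem in the action dimension of right-angled Coxeter groups.
\end{abstract}

\maketitle

\section{Introduction}

Bestvina, Kapovich and Kleiner \cite{BKK} defined the \emph{action dimension} $\actdim(G)$ of a group $G$ as the smallest dimension of a contractible manifold on which $G$ acts properly. If the action is also required to be cocompact, one gets the \emph{cocompact action dimension} $\cadim(G)$ of Okun and Schreve \cite{OS}. Manifolds here are topological and may have boundary. When $G$ has a finite classifying space $BG$, the first number is the smallest dimension of a manifold homotopy equivalent to $BG$, and the second is the smallest dimension of a compact one.

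Clearly $\actdim(G)\leq\cadim(G)$. Okun and Schreve, and later Banerjee \cite[Section 9]{Ban}, point out that no group with these finiteness properties is known for which the inequality is strict. The issue arises because some tools naturally apply only to $\cadim$. The reflection group trick needs a compact manifold, and so the equivalence in \cite{OS} between the Singer conjecture and the action dimension conjecture of Davis and Okun \cite{DO} is for the cocompact version of the latter. Similarly, the coarse van Kampen obstruction of \cite{Ban} is shown there to bound $\cadim$ from below, and its relation to $\actdim$ is left as a question.

Let us recall the evidence for equality. By Scott's theorem \cite{Sco}, a $3$-manifold with finitely generated fundamental group has a compact core. By a theorem of Stallings \cite{StE}, a PL $n$-manifold has a compact core whenever it is homotopy equivalent to a finite complex of dimension at most $n-3$. Venema \cite{Ven} found an open $4$-manifold homotopy equivalent to $S^2$ with no compact core, but of course $S^2\times D^2$ is a compact $4$-manifold of the same homotopy type. To separate $\cadim$ from $\actdim$, one has to rule out all compact manifolds at once, and one cannot do so with an invariant that bounds $\actdim$ from below.

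Our main theorem says that the two dimensions are different. We write $W_L$ for the right-angled Coxeter group of a finite flag complex $L$.

\begin{Theorem}\label{t:main}
For every $n\geq 6$ there is a finite flag complex $L$ such that every finite index subgroup $G$ of $W_L$ satisfies
\[
\actdim(G)=n\qquad\text{and}\qquad \cadim(G)=n+1 .
\]
\end{Theorem}

The commutator subgroup of $W_L$ has finite index, and it is the fundamental group of a finite nonpositively curved cube complex. So we get the following.

\begin{Corollary}\label{c:main}
For every $n\geq 6$ there is an open aspherical PL $n$-manifold $V$ which is homotopy equivalent to a finite complex, and such that no finite cover of $V$ is homotopy equivalent to a compact topological manifold of dimension at most $n$.
\end{Corollary}

Theorem \ref{t:main} rests on a way of turning a question about the lower central series of a group into a question about action dimension. Call a normal subgroup $K$ of a group $\pi$ \emph{relatively perfect} if $K=[\pi,K]$. Such a subgroup dies in every nilpotent quotient of $\pi$.

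\begin{Theorem}\label{t:criterion}
Let $n\geq 6$ and let $\pi$ be a finitely presented group. There is an algorithm that assigns a finite flag complex $L(w)$ to each word $w$ in the generators of $\pi$, so that the following hold for every finite index subgroup $G$ of $W_{L(w)}$.
\begin{enumerate}
\item $n\leq\actdim(G)\leq\cadim(G)\leq n+1$.
\item If $w$ lies in a relatively perfect subgroup of $\pi$, then $\actdim(G)=n$.
\item If $w$ survives in a finite $2$-group quotient of $\pi$, then $\actdim(G)=n+1$.
\end{enumerate}
\end{Theorem}

The main points of the argument are these.
\begin{itemize}
\item In (2), we build a manifold by attaching one handle after another, each repairing the homology created by earlier ones. The process need not stop, which is why the action need not be cocompact.
\item In (3), we use coarse Alexander duality to extend a principal bundle over the complement of a subspace. The van Kampen obstruction is a single cohomology class, whereas this obstruction can appear arbitrarily deep in the lower central series.
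\item We find a group $\pi$ and words $w_i$ for which (2) applies if a fixed Turing machine runs forever on input $i$, and (3) applies if it halts. It follows that no algorithm can list the flag complexes $L$ with $\actdim(W_L)\leq n$ (Corollary \ref{c:notre}).
\item On the other hand, a compact manifold with a given homotopy type can be found by a finite search, after passing to a finite cover. So the two dimensions cannot agree for all $i$.
\end{itemize}

Several of the ingredients go back to earlier work. Actions of $W_L$ are obtained from embeddings of $L$ by Davis's construction \cite{Dav}, as in \cite{DO,ADOS}. Coarse Alexander duality is developed in \cite{KK,BO}. Our extension of bundles is a coarse form of Stallings's theorem on central series \cite{St}, which Freedman, Krushkal and Teichner \cite{FKT} used to show that the classical van Kampen obstruction is incomplete. The contrast between finite and infinite homology equivalences is the one between Levine's algebraic closure \cite{Lev} and Bousfield's localization \cite{Bou}. Undecidability for finite quotients of groups goes back to Slobodskoi \cite{Slo}, and undecidability of embedding problems to \cite{MTW}. For the use of undecidability to prove existence theorems in geometry, see \cite{Wei}.

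\begin{overview}
Section \ref{s:prelim} collects facts about Coxeter groups and Borel--Moore homology. We define $L(w)$ in Section \ref{s:def} and construct the actions in Section \ref{s:ub}. Section \ref{s:duality} sets up coarse Alexander duality for a proper action, and Section \ref{s:lb} uses it to finish the proof of Theorem \ref{t:criterion}. In Section \ref{s:halt} we construct $\pi$ and the words $w_i$. Theorem \ref{t:main} is proved in Section \ref{s:proof}.
\end{overview}

\section{Preliminaries}\label{s:prelim}

\subsection{Right-angled Coxeter groups}
Our reference is \cite{Dav}. Let $L$ be a finite flag complex with vertex set $L^0$. The group $W_L$ is generated by one involution for each vertex, and two generators commute when they span an edge. Let $P_L\subset[0,1]^{L^0}$ be the set of points $x$ for which the vertices $s$ with $0<x_s<1$ span a simplex of $L$ (possibly empty). This is a finite nonpositively curved cube complex, and its fundamental group is the commutator subgroup $C_L$ of $W_L$. Its universal cover $\Sigma_L$ is the \emph{Davis complex}, a CAT(0) cube complex on which $W_L$ acts properly and cocompactly. We fix a vertex $o\in\Sigma_L$ lying over $0$.

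A full subcomplex $A\subset L$ determines a convex subcomplex $\Sigma_A\subset\Sigma_L$ through $o$, on which $W_A$ acts cocompactly. We have $\Sigma_{A*B}=\Sigma_A\times\Sigma_B$. If $A$ is a PL $(k-1)$-sphere, then $\Sigma_A$ is a contractible $k$-manifold. In particular it is a line when $A$ is a pair of points and a plane when $A$ is a circle.

We write $N_r(Z)$ for the closed $r$-neighborhood of $Z$. Since $W_A\cap W_B=W_{A\cap B}$, for every $r$ there is an $r'$ with
\begin{equation}\label{e:cap}
N_r(\Sigma_A)\cap N_r(\Sigma_B)\subset N_{r'}(\Sigma_{A\cap B}).
\end{equation}

\begin{Lemma}\label{l:reflect}
Let $N$ be a compact PL triangulated $(m-1)$-manifold whose interior contains $L$ as a full subcomplex. Suppose $\intr N$ is an open subset of the boundary of a contractible PL $m$-manifold $C$. Then $W_L$ acts properly on a contractible PL $m$-manifold. The action is cocompact if $C$ is compact.
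\end{Lemma}

\begin{proof}
For $s\in L^0$, let $C_s\subset\partial C$ be the star of $s$ in the barycentric subdivision of $N$. Since $L$ is full, a collection of these mirrors has nonempty intersection exactly when it is indexed by a simplex of $L$. The intersection is then the dual cell of that simplex, which is a ball. Glue the copies of $C$ in $W_L\times C$ along the mirrors. The result is a PL $m$-manifold with a proper $W_L$-action and quotient $C$. It is contractible because $C$ and all nonempty intersections of mirrors are contractible \cite[Chapters 8--11]{Dav}.
\end{proof}

\subsection{Borel--Moore homology}
We write $\HB_*$ for Borel--Moore homology with coefficients in $\ff$; see \cite[Chapter IX]{Ive}. It is functorial for proper maps and invariant under proper homotopy. For a closed subset $Z$ of an $m$-manifold $M$ without boundary, cap product with $[M]$ is an isomorphism
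\begin{equation}\label{e:AD}
\HH^j(M,M-Z;\ff)\cong\HB_{m-j}(Z),
\end{equation}
natural in $Z$. More generally, the cap product of a class in $\HH^*(M,M-Z;\ff)$ with a class in $\HB_*(Z')$, for $Z'\subset M$ closed, lies in $\HB_*(Z\cap Z')$. These products satisfy the usual associativity and projection formulas.

\section{The Coxeter group of a word}\label{s:def}

Fix $n\geq 6$ and a finitely presented group $\pi$. Every finite $2$-complex is homotopy equivalent to a polyhedron in $\rr^4$ \cite{StE,DR}. Taking a regular neighborhood, we fix a compact connected codimension zero PL submanifold $X\subset S^{n-2}$ with $\pi_1X=\pi$ and nonempty boundary. Let $J$ be the closure of $S^{n-2}-X$.

Given a word $w$, choose an embedded PL circle $a\subset\intr X$ representing its conjugacy class, and a regular neighborhood $R\subset \intr X$ of $a$. Choose a flag PL triangulation $S$ of $S^{n-2}$ such that
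\begin{itemize}
\item $J$, $R$ and $a$ are full subcomplexes, and
\item $J$ contains the whole star of some vertex $v$, and also a vertex $v'$ outside that star.
\end{itemize}
These choices can be made algorithmically. One searches through the subdivisions of a fixed triangulation for a simple edge loop and a homotopy from it to $w$, and then subdivides barycentrically a few times. Now add three new vertices and define
\[
L=L(w)=(p_0*S)\cup(p_1*J)\cup(p_2*R).
\]
This complex is flag, because $J$ and $R$ are full in $S$. We write $\Sigma=\Sigma_L$.

Let $Y$ be the full subcomplex of $S$ spanned by the vertices not in $J$. It is a deformation retract of $S-J=\intr X$. Hence $\pi_1Y=\pi$, and $a\subset Y$ represents $w$.

\section{Upper bounds}\label{s:ub}

\subsection{A first approximation}
Take two more copies $S_1,S_2$ of $S$. Glue the ball $p_1*S_1$ to the ball $p_0*S$ along $J$, and call the result $N_0$. Then glue on the ball $\Delta=p_2*S_2$ along $R$, and call the result $N$. It is a triangulated PL $(n-1)$-manifold containing $L$ as a full subcomplex.

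The boundary of $N_0$ is the double of $X$. Filling it with $V_0=X\times[0,1]$, pinched along $\partial X$, gives a sphere $N_0\cup V_0=\partial B^n$. Here $X\times\{0\}$ is the copy of $X$ in $S$. Define
\[
C_1=B^n\cup_{R\times[0,\frac12]}\bigl(\Delta\times[0,\tfrac12]\bigr).
\]
The circle $a$ is unknotted in $S$, since $n-2\geq 4$. So $C_1$ is $B^n$ with one $2$-handle attached, and $C_1\simeq S^2$. It is spin, because both balls induce on $R$ the restriction of the unique spin structure of $S$.

The boundary of $C_1$ contains $N=N_0\cup(\Delta\times\{0\})$. Let $V_1$ be the closure of $\partial C_1-N$, and let $V_0'\simeq X$ be the closure of $V_0-(R\times[0,\frac12])$. Then $V_1$ is $V_0'$ with a $2$-handle attached along $a\times\{\frac12\}$, whose core is parallel to the core of the handle of $C_1$. Therefore
\begin{equation}\label{e:V1}
V_1\simeq X\cup_aD^2\qquad\text{and}\qquad \HH_*(V_1,V_0';\zz)\cong\HH_*(C_1,B^n;\zz).
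\end{equation}
Finally, we enlarge $N$ by a thin triangulated collar, and shrink $V_1$ accordingly, so that $L$ is a full subcomplex of the interior of $N$.

\begin{Prop}\label{p:n+1}
$W_L$ acts properly and cocompactly on a contractible $(n+1)$-manifold.
\end{Prop}

\begin{proof}
A generator of $\pi_2(C_1)$ is represented by an embedded sphere in $\intr C_1$, and its normal bundle is trivial because $C_1$ is spin. Attach a $3$-handle to $C_1\times[-1,1]$ along this sphere in $\intr C_1\times\{1\}$. We get a compact contractible manifold whose boundary contains $N\times[-1,1]$. Triangulate $N\times[-1,1]$ with $N\times\{0\}$ as a full subcomplex and apply Lemma \ref{l:reflect}.
\end{proof}

\subsection{An infinite sequence of handles}
To stay in dimension $n$, we have to kill $\pi_2(C_1)$ by handles attached along $V_1$. We first find the corresponding cells, by a familiar variant of the plus construction.

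\begin{Lemma}\label{l:plus}
Suppose $w$ lies in a relatively perfect subgroup $K$ of $\pi$. Then there is a complex $X'$, obtained from $X\cup_aD^2$ by attaching countably many $2$-cells and $3$-cells, such that $\HH_*(X',X;\zz)=0$.
\end{Lemma}

\begin{proof}
We use integer coefficients. Attach $2$-cells to $X$ along a countable generating set of $K$, the first of them along $a$. The resulting complex $\hat X$ has fundamental group $\pi/K$. Since $K\subset[\pi,\pi]$, the map $\HH_1(X)\to\HH_1(\hat X)$ is injective, so $\HH_2(\hat X)\to\HH_2(\hat X,X)$ is onto.

The exact sequence $\HH_2(\pi)\to\HH_2(\pi/K)\to K/[\pi,K]=0$ shows that $\HH_2(X)\to\HH_2(\pi/K)$ is onto. By Hopf's theorem, every class in $\HH_2(\hat X)$ is then the sum of a spherical class and a class from $X$. Hence $\pi_2(\hat X)\to\HH_2(\hat X,X)$ is onto. The target is free abelian. Attach $3$-cells along spheres that map to a basis.
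\end{proof}

\begin{Prop}\label{p:n}
If $w$ lies in a relatively perfect subgroup of $\pi$, then $W_L$ acts properly on a contractible PL $n$-manifold.
\end{Prop}

\begin{proof}
Write the complex of Lemma \ref{l:plus} as an increasing union $X\cup_aD^2=X_1\subset X_2\subset\cdots$, adding at most one cell at each step. We construct compact spin manifolds $C_1\subset C_2\subset\cdots$ with $\partial C_k=N\cup V_k$. Each has the form $C_k=C_1\cup_{V_1}T_k$, where $T_k$ is a collar on $V_1$ with $2$-handles and $3$-handles attached, and the equivalence $V_1\simeq X_1$ of \eqref{e:V1} extends to an equivalence $T_k\simeq X_k$.

Suppose $C_k$ has been constructed. Turning the handles upside down, we see that $T_k$ is obtained from $V_k$ by attaching handles of index at least $n-3\geq3$. So $V_k\to T_k$ is $2$-connected, and the attaching map of the next cell is homotopic to a map of a $1$-sphere or $2$-sphere into $\intr V_k$. Since $\dim V_k\geq5$, we can make this map an embedding. Its normal bundle is trivial because $V_k$ is spin, and for a circle we choose the framing for which the spin structure extends over the handle. Add a collar on $V_k$ and attach the handle. This gives $C_{k+1}$, with $\intr V_k\subset\intr C_{k+1}$.

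Let $C=\intr N\cup\bigcup_k\intr C_k$. This is a PL manifold with boundary $\intr N$. It is simply connected, since it is built from a ball by handles of index at least $2$. By \eqref{e:V1} and excision,
\[
\tilde\HH_*(C;\zz)=\varinjlim\HH_*(C_k,B^n;\zz)=\varinjlim\HH_*(X_k,X;\zz)=\HH_*(X',X;\zz)=0 .
\]
So $C$ is contractible, and Lemma \ref{l:reflect} applies.
\end{proof}

\section{Coarse Alexander duality for a proper action}\label{s:duality}

\begin{Assumption}
In this section and the next, $\Gamma$ is a finite index subgroup of $C_L$ acting properly on a contractible $n$-manifold $M$ without boundary. Coefficients are in $\ff$.
\end{Assumption}

Since $\Gamma$ is torsion-free, both $\Sigma/\Gamma$ and $M/\Gamma$ are classifying spaces for $\Gamma$. Choose equivariant maps $f:\Sigma\to M$ and $g:M\to\Sigma$, and an equivariant homotopy $h$ from the identity of $M$ to $fg$. Choose closed $\Gamma$-invariant cocompact subsets $M_1\subset M_2\subset\cdots$ exhausting $M$, with $f(\Sigma)\subset M_1$ and $M_r\subset\intr M_{r+1}$. Cocompactness gives the following.
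\begin{itemize}
\item[(a)] The maps $f$, $g|_{M_r}$ and $h|_{M_r\times[0,1]}$ are proper, and $gf$ moves points a bounded distance.
\item[(b)] For every $r$ there is an $r'$ such that the $h$-track of each point of $M_r$ lies in $M_{r'}$, and its image under $g$ has diameter at most $r'$.
\end{itemize}
For a closed set $Z\subset\Sigma$, the role of the $r$-neighborhood of $f(Z)$ is played by the closed set
\[
Z_r=M_r\cap g^{-1}(N_r(Z)).
\]
Note that $(Z\cup Z')_r=Z_r\cup Z'_r$ and $Z_r\subset\intr Z_{r+1}$. All direct limits below are taken as $r\to\infty$.

\begin{Lemma}\label{l:CAD}
If $Z\subset\Sigma$ is closed and convex, then $f_*:\HB_*(Z)\to\varinjlim\HB_*(Z_r)$ is an isomorphism. Consequently
\[
\varinjlim\HH^j(M,M-Z_r)\cong\HB_{n-j}(Z).
\]
\end{Lemma}

\begin{proof}
By (a), $f$ and $g$ give proper maps between the systems $\{N_r(Z)\}$ and $\{Z_r\}$, up to a shift of the index. After a further shift, both composites are properly homotopic to inclusions. For $gf$ we use the geodesic homotopy, and for $fg$ we use $h$ and (b). So the two direct limits of Borel--Moore homology agree. By convexity, each $N_r(Z)$ properly deformation retracts to $Z$. The second statement follows from \eqref{e:AD}.
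\end{proof}

We will use degree zero in a concrete form. Let
\[
\cA(Z)=\varinjlim\HH^0(M-Z_r),
\]
so that an element of $\cA(Z)$ is a locally constant $\ff$-valued function on some $M-Z_r$. Since $M$ is acyclic, the coboundary $\delta$ and \eqref{e:AD} identify $\cA(Z)$ modulo constants with $\varinjlim\HB_{n-1}(Z_r)$. Thus a class $z\in\HB_{n-1}(Z)$ has a \emph{side function} in $\cA(Z)$, corresponding to $f_*z$. It is well defined up to adding a constant.

We say that $u\in\cA(Z)$ \emph{equals $\epsilon$ along} $Z'$ if for every $r$ there is an $r'$ such that $u=\epsilon$ on $Z'_r-Z_{r'}$.

\begin{Lemma}\label{l:along}
If $u\circ f=\epsilon$ on $Z'-N_\rho(Z)$ for some $\rho$, then $u$ equals $\epsilon$ along $Z'$.
\end{Lemma}

\begin{proof}
Let $x\in Z'_r-Z_{r'}$ with $r'\geq r$. Then $g(x)$ is within $r$ of some $z\in Z'$, and is more than $r'$ away from $Z$. Join $x$ to $f(z)$ by its $h$-track, followed by the image under $f$ of the geodesic from $g(x)$ to $z$. By (a) and (b), the image of this path under $g$ has diameter bounded in terms of $r$. So if $r'$ is large, the path lies in the domain of $u$, and $z\notin N_\rho(Z)$. Hence $u(x)=u(f(z))=\epsilon$.
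\end{proof}

\section{Lower bounds}\label{s:lb}

The obstruction comes from three convex subcomplexes of $\Sigma$:
\[
E=\Sigma_S,\qquad F=\Sigma_{J*\{p_0,p_1\}}=\Sigma_J\times\rr,\qquad D=\Sigma_{a*\{p_0,p_2\}}=\Sigma_a\times\rr .
\]
The space $E$ is a contractible $(n-1)$-manifold. It meets $F$ in $\Sigma_J\times\{0\}$ and $D$ in the plane $\Sigma_a\times\{0\}$. By \eqref{e:cap}, points close to both $E$ and $F$ are close to $\Sigma_J$, and the points within a given distance of both $F$ and $D$ form a bounded set.

We will show that $F$ has to cross the hypersurface $E$ in $M$. This forces the complement of $F$ in $M$ to have the same cohomology as the complement of $\Sigma_J$ in $E$. The loop $a$ lives in the second complement, and $D$ kills it in the first.

\subsection{The subspace $F$ crosses $E$}
Let $s\in\cA(E)$ be a side function of $[E]$. By Lemma \ref{l:CAD}, the elements of $\cA(E)$ are $0$, $1$, $s$ and $s+1$, and they are distinct. For large $c$, the function $s\circ f$ is defined, and hence constant, on each of the connected sets $\Sigma_J\times[c,\infty)$ and $\Sigma_J\times(-\infty,-c]$.

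\begin{Lemma}\label{l:cross}
These two constants are different.
\end{Lemma}

\begin{proof}
Let $T\subset E$ be the hyperplane dual to the edge at $o$ labelled $v$. It is a contractible $(n-2)$-manifold parallel to $\Sigma_{\mathrm{Lk}_S(v)}$, and it lies in $\Sigma_J$ because $J$ contains the star of $v$. It cuts $E$ into two closed convex half-spaces $H_1$ and $H_2$. Put
\[
H_+=T\times[0,\infty),\qquad H_-=T\times(-\infty,0]
\]
inside $F$. These are four $(n-1)$-manifolds with common boundary $T$, and points close to two of them are close to $T$. Let $t\in\cA(H_1\cup H_+)$ and $t'\in\cA(H_2\cup H_+)$ be side functions of the fundamental classes of $H_1\cup H_+$ and $H_2\cup H_+$. The sum of these classes is $[E]$, so $s+t+t'$ is constant in $\cA(E\cup H_+)$.

Suppose the lemma fails. Adding a constant to $s$ and using Lemma \ref{l:along}, we may assume that $s=0$ along both $H_+$ and $H_-$. Let $U_r$ be the subset of $M-E_r$ where $s=1$.

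\emph{Step 1.} Since $s=0$ along $H_+$, the function $t$ is defined on $U_r$ for large $r$. Extending $t|_{U_r}$ by zero gives an element of $\cA(E)$ that vanishes where $s$ does. This element is $0$ or $s$, so $t$ is constant on $U_r$ for large $r$. Normalize $t$ so that this constant is $0$, and normalize $t'$ so that
\[
s+t+t'=1 .
\]
Then $t'$ also vanishes on $U_r$ for large $r$.

\emph{Step 2.} The line $\ell=\Sigma_{\{v,v'\}}\subset\Sigma_J$ crosses $T$ once. By \eqref{e:cap}, it meets each neighborhood of $T$ in a bounded set. Consider the quadrant $(\ell\cap H_2)\times(-\infty,0]$ in $F$. It meets each neighborhood of $H_1\cup H_+$ in a bounded set, and its two boundary rays go infinitely far from $T$ inside $H_2$ and $H_-$.

The set $H_2-N_\rho(T)$ is connected, because $E-N_\rho(T)$ has exactly two components by \eqref{e:AD}. The set $H_--N_\rho(T)$ is connected as well. So for large $\rho$ the function $t\circ f$ is constant on each of them, and the quadrant shows that the two values agree. By Lemma \ref{l:along}, $t$ has the same value along $H_2$ as along $H_-$. In the same way, $t'$ has the same value along $H_1$ as along $H_-$.

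Along $H_-$ we have $t+t'=1$. So $t=1$ along $H_2$, or $t'=1$ along $H_1$. By symmetry we may assume the former.

\emph{Step 3.} Fix $r$ so large that $t=0$ on $U_r$. We have $t=1$ on $(H_2)_{r+1}-(H_1\cup H_+)_{r'}$ for some $r'$. Points close to both $H_2$ and $H_+$ are close to $T\subset H_1$. Hence $U_r$ is disjoint from $(H_2)_{r+1}-(H_1)_{r''}$ for some $r''\geq r$. It follows that the indicator function of $U_r$ is locally constant on all of $M-(H_1)_{r''}$. So $s$ comes from $\cA(H_1)$. But $\HB_{n-1}(H_1)=0$, so $\cA(H_1)$ consists of constants by Lemma \ref{l:CAD}. This contradicts the fact that $s$ is not constant.
\end{proof}

\subsection{Comparing the complements}
Let $e=f|_E$, and put
\[
B_r=M-F_r,\qquad A_r=e^{-1}(B_r)\subset E .
\]
These open sets decrease as $r$ grows.

\begin{Prop}\label{p:iso}
The map $e^*:\varinjlim\HH^j(B_r)\to\varinjlim\HH^j(A_r)$ is an isomorphism for all $j\geq1$.
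\end{Prop}

\begin{proof}
Since $M$ and $E$ are contractible, it is enough to show that the first of the following maps is an isomorphism for every $k$:
\begin{equation}\label{e:comp}
\varinjlim\HH^k(M,B_r)\xrightarrow{\ e^*\ }\varinjlim\HH^k(E,A_r)\xrightarrow{\ e_*(\,\cdot\,\cap[E])\ }\varinjlim\HB_{n-1-k}\bigl((\Sigma_J)_r\bigr).
\end{equation}
By (a) and \eqref{e:cap}, the sets $E-A_r$ are interleaved with the metric neighborhoods of $\Sigma_J$ in $E$. So duality in $E$ identifies the middle group with $\HB_{n-1-k}(\Sigma_J)$, and the second map is an isomorphism by Lemma \ref{l:CAD}. It remains to show that the composite is an isomorphism.

By Lemma \ref{l:CAD} and the K\"unneth formula, each class $u$ in the first group satisfies
\[
u\cap[M]=f_*(z\times[\rr])
\]
for a unique $z\in\HB_{n-1-k}(\Sigma_J)$, and $u\mapsto z$ is an isomorphism. By the definition of $s$, we have $e_*[E]=\delta s\cap[M]$. For large $r$ we can therefore compute in $\HB_*(E_r\cap F_r)$:
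\begin{align*}
e_*(e^*u\cap[E])&=u\cap e_*[E]=u\cap(\delta s\cap[M])=\delta s\cap(u\cap[M])\\
&=f_*\bigl(\delta(s\circ f)\cap(z\times[\rr])\bigr).
\end{align*}
By Lemma \ref{l:cross}, the restriction of $\delta(s\circ f)$ to $F=\Sigma_J\times\rr$ is pulled back from the generator of $\HH^1(\rr,\rr-[-c,c])$. So the last expression becomes $f_*z$ in $\HB_*((\Sigma_J)_{r'})$ for large $r'$. Thus the composite \eqref{e:comp} is $u\mapsto f_*z$, which is an isomorphism by Lemma \ref{l:CAD}.
\end{proof}

\begin{Corollary}\label{c:bundle}
Let $Q$ be a finite $2$-group and $\xi$ a principal $Q$-bundle over $A_r$. Then for some $r'\geq r$ there is a principal $Q$-bundle $\eta$ over $B_{r'}$ with $e^*\eta\cong\xi|_{A_{r'}}$.
\end{Corollary}

\begin{proof}
We induct on the order of $Q$, increasing $r$ whenever needed. The trivial group needs no argument. Otherwise, let $\bar Q$ be the quotient of $Q$ by a central subgroup of order two. By induction, the $\bar Q$-bundle associated to $\xi$ is $e^*\bar\eta$ for some $\bar\eta$ over $B_r$. The obstruction to lifting $\bar\eta$ to a $Q$-bundle is a class in $\HH^2(B_r)$ whose pullback to $A_r$ is zero. By Proposition \ref{p:iso}, it vanishes after increasing $r$, so $\bar\eta$ has a lift $\eta$.

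Now $\xi$ and $e^*\eta$ are two lifts of the same $\bar Q$-bundle, so they differ by a twist with a class in $\HH^1(A_r)$. After increasing $r$ again, this class comes from $\HH^1(B_r)$. Twisting $\eta$ by it gives the required bundle.
\end{proof}

\subsection{The obstruction}

\begin{Lemma}\label{l:psi}
There is a map $\psi:E-\Sigma_J\to Y$ that sends a simple loop in $\Sigma_a$ encircling $o$ to a loop freely homotopic to $a^{\pm1}$.
\end{Lemma}

\begin{proof}
For $x\in E-\Sigma_J$, let $\bar x$ be the point on the shortest geodesic from $\Sigma_J$ to $x$ at distance $\min\{\frac12,d(x,\Sigma_J)\}$ from $\Sigma_J$. It depends continuously on $x$. Project $\bar x$ to $P_S\subset[0,1]^{S^0}$, and keep only the coordinates indexed by vertices of $Y$.

These coordinates vanish on $\Sigma_J$, so at $\bar x$ they are at most $\frac12$. Hence the nonzero ones span a simplex of $Y$. They are not all zero, because their common zero set in $E$ is a subcomplex having $\Sigma_J$ as a component, and the other components are at distance at least $1$ from $\Sigma_J$. Rescaling them to have sum $1$ gives a point $\psi(x)\in Y$.

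The map $\psi$ takes a small circle around $o$ in the plane $\Sigma_a$ homeomorphically onto $a$. Any simple loop encircling $o$ is homotopic to this circle, up to orientation, in $\Sigma_a-\{o\}\subset E-\Sigma_J$.
\end{proof}

\begin{Prop}\label{p:obstruction}
Under the assumption of Section \ref{s:duality}, $w$ lies in the kernel of every homomorphism $\varphi$ from $\pi$ to a finite $2$-group $Q$.
\end{Prop}

\begin{proof}
The homomorphism $\varphi$ defines a principal $Q$-bundle over $Y$. Let $\xi$ be its pullback by $\psi$. For large $r$ we have $A_r\subset E-\Sigma_J$, and by Corollary \ref{c:bundle} we may assume that $\xi|_{A_r}\cong e^*\eta$ for a bundle $\eta$ over $B_r$.

The set $D\cap f^{-1}(F_r)$ is bounded. So it lies in the interior of $\Omega\times[-c,c]$ for some $c$ and some closed disc $\Omega\subset\Sigma_a$ with $o$ in its interior. The loop $\gamma=\partial\Omega\times\{0\}$ lies in $A_r$, and it bounds the disc $(\partial\Omega\times[0,c])\cup(\Omega\times\{c\})$, which $f$ maps into $B_r$. So $\eta$ has trivial holonomy along $e(\gamma)$, and $\xi$ has trivial holonomy along $\gamma$. By Lemma \ref{l:psi}, the latter holonomy is conjugate to $\varphi(w)^{\pm1}$.
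\end{proof}

\begin{proof}[Proof of Theorem \ref{t:criterion}]
Let $\Gamma=G\cap C_L$. A proper action on a contractible manifold restricts to the interior, and we may multiply by $\rr$. So if $\actdim(G)\leq m$, then $\Gamma$ acts freely and properly on a contractible $m$-manifold $M$ without boundary.

Suppose this happens with $m=n-1$. The group $\Gamma\cap W_S$ is the fundamental group of a closed aspherical $(n-1)$-manifold, so $M/(\Gamma\cap W_S)$ has nonzero top mod $2$ homology and is compact. This is impossible, since $\Gamma\cap W_S$ has infinite index in $\Gamma$. Together with Proposition \ref{p:n+1}, this proves (1). Given (1), part (2) follows from Proposition \ref{p:n}, and part (3) from Proposition \ref{p:obstruction}.
\end{proof}

\section{Relatively perfect subgroups and the halting problem}\label{s:halt}

Fix a deterministic Turing machine whose halting set $\mathcal H\subset\mathbb N$ is not recursive. Since $\mathcal H$ is recursively enumerable, its complement is not.

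\begin{Prop}\label{p:halt}
There are a finitely presented group $\pi$ and a computable sequence of words $w_i$ in its generators such that
\begin{enumerate}
\item if $i\notin\mathcal H$, then $w_i$ lies in a relatively perfect subgroup of $\pi$;
\item if $i\in\mathcal H$, then $w_i$ survives in a finite $2$-group quotient of $\pi$.
\end{enumerate}
\end{Prop}

\begin{proof}
We use Post's encoding of the machine as a rewriting system; see \cite[Chapter 12]{Rot}. It consists of a finite alphabet $\mathsf A$, some of whose letters are called states, and finitely many rules $\lambda\to\mu$, where the words $\lambda$ and $\mu$ each contain exactly one state. At most one rule applies to a word with exactly one state. The initial configuration for input $i$ is such a word $c_i$, computable from $i$. Rewriting $c_i$ terminates if and only if $i\in\mathcal H$.

\emph{A ring.} Add a letter $\tau$ that counts the steps. Let $\mathsf M$ be the monoid generated by $\mathsf A\cup\{\tau\}$, with the relations that $\tau$ is central and that $\lambda=\tau\mu$ for each rule $\lambda\to\mu$. The monoid algebra $\Lambda=\ff[\mathsf M]$ is a finitely presented ring. Let $I$ be the ideal generated by $\mathsf A\cup\{\tau\}$. Then $\Lambda/I=\ff$, and $I^k$ is spanned by the elements of $\mathsf M$ that can be written as words of length at least $k$. In particular $\Lambda/I^k$ is finite.

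Suppose $i\notin\mathcal H$, and let $c_i=d_0,d_1,d_2,\dots$ be the successive configurations. Then $d_m=\tau d_{m+1}$ in $\Lambda$. So the two-sided ideal $\mathfrak a\subset I$ generated by all the $d_m$ contains $c_i$ and satisfies $\mathfrak a=\tau\mathfrak a$.

Suppose $i\in\mathcal H$, and that rewriting $c_i$ ends at the word $d$ after $m$ steps. Consider the set of expressions $\tau^jx$, where $0\leq j\leq m$ and $x$ is a word in $\mathsf A$ that rewrites to $d$ in exactly $m-j$ steps. This set contains $c_i$. Because rewriting is deterministic, the set is closed under applying a relation $\lambda=\tau\mu$ in either direction. Its members have bounded length, since each step changes the length by a bounded amount. So the words equal to $c_i$ in $\mathsf M$ have bounded length, and $c_i\notin I^k$ for large $k$.

\emph{A group.} The Steinberg group $\St_4(\Lambda)$ has generators $x_{jl}(\alpha)$, for $\alpha\in\Lambda$ and $j\neq l$ in $\{1,2,3,4\}$. It maps to $\GL_4(\Lambda)$ by sending them to elementary matrices, and
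\begin{equation}\label{e:St}
[x_{jh}(\alpha),x_{hl}(\beta)]=x_{jl}(\alpha\beta)\qquad\text{for distinct }j,h,l .
\end{equation}
By a theorem of Krsti\'c and McCool \cite{KM}, $\St_m$ of a finitely presented ring is a finitely presented group for $m\geq4$. Let $\pi$ be the kernel of $\St_4(\Lambda)\to\GL_4(\Lambda/I)$. It has finite index, so it is finitely presented, and it contains $x_{jl}(\alpha)$ for all $\alpha\in I$. Put
\[
w_i=x_{12}(c_i)\in\pi .
\]
Using \eqref{e:St}, we can write $w_i$ explicitly as an iterated commutator of the finitely many elements $x_{jl}(y)\in\pi$ with $y\in\mathsf A$. So it is a computable word in the generators of $\pi$.

If $i\in\mathcal H$, choose $k$ with $c_i\notin I^k$. The image of $\pi$ in $\GL_4(\Lambda/I^k)$ consists of matrices congruent to the identity modulo $I$, so it is a finite $2$-group. The image of $w_i$ is not trivial.

If $i\notin\mathcal H$, let $K\subset\pi$ be the normal closure in $\St_4(\Lambda)$ of all $x_{jl}(\alpha)$ with $\alpha\in\mathfrak a$. It contains $w_i$. Each such $\alpha$ is $\tau\beta$ with $\beta\in\mathfrak a$, so
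\[
x_{jl}(\alpha)=[x_{jh}(\tau),x_{hl}(\beta)]\in[\pi,K].
\]
Since $[\pi,K]$ is normal in $\St_4(\Lambda)$, we get $K=[\pi,K]$.
\end{proof}

Fix $n\geq6$ and put $L_i=L(w_i)$. By Theorem \ref{t:criterion}, every finite index subgroup $G$ of $W_{L_i}$ satisfies
\begin{equation}\label{e:dich}
\actdim(G)=\begin{cases}n&\text{if }i\notin\mathcal H,\\ n+1&\text{if }i\in\mathcal H.\end{cases}
\end{equation}

\begin{Corollary}\label{c:notre}
For $n\geq6$, the set of finite flag complexes $L$ with $\actdim(W_L)\leq n$ is not recursively enumerable.
\end{Corollary}

\section{Cocompact actions}\label{s:proof}

Let $\cC$ be the set of those $i$ for which some connected finite cover of $P_{L_i}$ is homotopy equivalent to a compact PL $n$-manifold.

\begin{Lemma}\label{l:re}
The set $\cC$ is recursively enumerable, and it is disjoint from $\mathcal H$.
\end{Lemma}

\begin{proof}
The finite covers of $P_{L_i}$ can be listed as finite simplicial complexes. The compact PL $n$-manifolds can be listed too, since a finite complex is one exactly when each vertex link has a subdivision isomorphic to a subdivision of the standard $(n-1)$-sphere or $(n-1)$-ball. By simplicial approximation, a homotopy equivalence between finite complexes is witnessed by finitely many simplicial maps and simplicial homotopies on subdivisions. Searching through all these data enumerates $\cC$.

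If $i\in\cC$, then a finite index subgroup of $W_{L_i}$ acts properly on the universal cover of a compact aspherical $n$-manifold. So $i\notin\mathcal H$ by \eqref{e:dich}.
\end{proof}

\begin{Lemma}\label{l:PL}
If a finite index subgroup $G$ of $W_{L_i}$ has $\cadim(G)=n$, then $i\in\cC$.
\end{Lemma}

\begin{proof}
The group $\Gamma=G\cap C_{L_i}$ is the fundamental group of a compact aspherical topological $n$-manifold $V$. Since $n\geq6$, the only obstruction to a PL structure on $V$ is the Kirby--Siebenmann class in $\HH^4(V;\ff)=\HH^4(\Gamma;\ff)$, which is natural under coverings \cite{KS}. Right-angled Coxeter groups are virtually compact special \cite{HW}, and virtually compact special groups are good in the sense of Serre \cite{MZ}. In particular, every class in $\HH^4(\Gamma;\ff)$ vanishes on some finite index subgroup. So a finite cover of $V$ is a PL manifold. It is homotopy equivalent to a finite cover of $P_{L_i}$.
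\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:re}, $\cC$ is a recursively enumerable subset of $\mathbb N-\mathcal H$. Since $\mathbb N-\mathcal H$ is not recursively enumerable, there is an $i$ that lies in neither $\mathcal H$ nor $\cC$. Let $L=L_i$, and let $G$ have finite index in $W_L$. Then $\actdim(G)=n$ by \eqref{e:dich}, and $\cadim(G)\neq n$ by Lemma \ref{l:PL}. Hence $\cadim(G)=n+1$ by Theorem \ref{t:criterion}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
For this $L$, let $V$ be the quotient by $C_L$ of the interior of the manifold in Proposition \ref{p:n}. It is an aspherical PL $n$-manifold homotopy equivalent to $P_L$. The claim about its finite covers is the statement that finite index subgroups of $C_L$ have $\cadim>n$. In particular, $V$ is not compact.
\end{proof}

\begin{Remark}
The proof does not exhibit a topological invariant that rules out compact models, and it does not give a small example. It can be made to produce a specific one. Take the machine in Section \ref{s:halt} to be universal. By Kleene's recursion theorem, one can compute an input $i$ on which it enumerates $\cC$ and halts exactly when it finds $i$. Since $\cC$ is disjoint from $\mathcal H$, this $i$ lies in neither set.
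\end{Remark}

We used $n\geq6$ to realize $\pi$ by a submanifold of $S^{n-2}$ and to embed $2$-spheres in $(n-1)$-manifolds. Also, our groups contain large flats, which come from the product structure of $F$ and $D$.

\begin{Question}
Is there a group with a finite classifying space for which $\actdim<\cadim$ and $\actdim$ is $4$ or $5$? Is there a hyperbolic group with $\actdim<\cadim$?
\end{Question}

\end{document}
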